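\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\diag}{diag}

\title{On irreducible flat tori in odd-dimensional spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Flat $n$-dimensional tori in the sphere $S^{2n-1}$ which are not products of lower-dimensional submanifolds, not even locally, are shown to exist for every $n\geq3$. The tori are embedded and real-analytic and may be found in any $C^1$-neighbourhood of any Clifford torus. They are obtained by separating variables in the generalised wave equation and solving the associated period problem. In even dimensions, the fundamental forms are given explicitly in terms of Jacobi elliptic functions and a complex structure on $\R^n$. Variation of the latter deforms a product of flat two-dimensional tori isometrically into irreducible tori. In odd dimensions, one of the elliptic functions is replaced by a system of coupled oscillators and the periods are closed by a fixed point argument.
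\end{abstract}

\section{Introduction}

Flat surfaces in the three-dimensional sphere are among the classical objects of differential geometry. Bianchi \cite{Bianchi} generated them from pairs of curves. The problem of describing the compact ones was posed by Yau \cite{Yau} and, following Pinkall's work on Hopf tori \cite{Pinkall}, solved by Kitagawa \cite{Kitagawa} and Weiner \cite{Weiner}. In higher dimensions, Cartan \cite{Cartan} showed that $S^{2n-1}$ is the smallest sphere which contains flat $n$-dimensional submanifolds, and Moore \cite{Moore} proved that the complete simply connected ones carry global coordinates along asymptotic lines. The Gauss--Codazzi equations of these submanifolds form Tenenblat's generalised wave equation \cite{Tenenblat}. Large classes of its solutions have been produced by B\"acklund and Ribaucour transformations \cite{Tenenblat,DT}, inverse scattering \cite{ABT,Terng} and loop group methods \cite{FP,Brander}.

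Much less is known about compact examples if $n\geq3$. Brander \cite{Brander}, who constructed infinitely many real-analytic flat immersions of $\R^n$ into $S^{2n-1}$, raised the question of finding solutions with $n$ independent periods, that is, flat $n$-tori. The obvious examples are the Clifford tori
\begin{equation}\label{clifford}
 (\psi_1,\dots,\psi_n)\mapsto(\xi_1e^{i\psi_1},\dots,\xi_ne^{i\psi_n})\in\C^n,\qquad \xi_j>0,\quad|\xi|=1,
\end{equation}
and, more generally, products of circles and flat tori lying in three-spheres. To the best of our knowledge, no others have been found. It has therefore been open whether there are any flat tori in $S^{2n-1}$ beyond those supplied by the two-dimensional theory. A question of the same kind for surfaces in $\R^4$ was answered by G\'alvez and Mira \cite{GM}, but their new tori are not contained in spheres.

Our point of departure is an explicit formula. Let $n$ be even, let $J$ be a skew-symmetric orthogonal $n\times n$ matrix and put
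\begin{equation}\label{explicit}
 A=(\Id-M)(\Id+M)^{-1},\qquad M_{ij}=\frac{k}{k'}\,J_{ij}\cn(x_i,k)\cn(x_j,k),\qquad k'=\sqrt{1-k^2}.
\end{equation}
It turns out that $A$ solves the generalised wave equation. If $J$ consists of $2\times2$ blocks then the associated submanifold is a product of surfaces, whereas a generic $J$ couples all $n$ variables. For $n=2$, formula \eqref{explicit} is an instance of the separation of variables familiar from Lamb's treatment of the sine-Gordon equation \cite{Lamb}. Products of elliptic functions also occur in the solutions of the related Bourlet-type equations given in \cite{RS}.

Here, we answer the above question in all dimensions: \emph{for every $n\geq3$, every Clifford torus in $S^{2n-1}$ is a $C^1$-limit of embedded real-analytic flat tori, no open piece of which is a product} (Corollary \ref{main}). In Section 2, we recall the parametrisation in which the asymptotic lines are diagonal to the lines of curvature and derive a criterion for irreducibility. In Section 3, the period problem for solutions with reflection symmetries is reduced to the determination of $n$ angles. This use of reflections is modelled on the construction of tori of constant mean curvature by Wente \cite{Wente} and Abresch \cite{Abresch}. Section 4 contains the proof of \eqref{explicit} and the construction of the tori of even dimension. Their metric proves to be independent of $J$, so that they are isometric deformations of products.

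Complex structures are not available in odd dimensions and, in particular, in the first case $n=3$. In Section 5, we therefore distinguish one variable and let the matrix $J$ depend on it. This leads to a system of $n-1$ coupled oscillators. The linearised period problem is governed by a skew-symmetric matrix of size $n-1$, which can be made invertible precisely when $n$ is odd. Thus, the two constructions complement each other.

\section{Lines of curvature on flat submanifolds of $S^{2n-1}$}

We denote the standard basis of $\R^n$ by $\e_j$, the columns of a matrix $A$ by $A_j$ and differentiation with respect to $x_j$ by $\partial_j$. Furthermore, $u\wedge v=uv^T-vu^T$.

\begin{definition}
A real-analytic map $A:\R^n\to O(n)$ is termed a \emph{solution of the generalised wave equation} if there exist functions $\beta_{ij}$, with $\beta_{ii}=0$, such that, for all $i\neq j$,
\begin{gather}
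 \partial_jA_i=\beta_{ji}A_j,\label{codazzi}\\
 \partial_i\beta_{ij}+\partial_j\beta_{ji}+\sum_l\beta_{li}\beta_{lj}=0.\label{gauss}
\end{gather}
\end{definition}

Cross-differentiation of \eqref{codazzi} yields $\partial_l\beta_{ij}=\beta_{il}\beta_{lj}$ for distinct $i,j,l$. Together with \eqref{codazzi} and \eqref{gauss}, these relations make the well-known linear system \cite{ABT,Terng}
\begin{equation}\label{lax}
 \partial_jX_i=\beta_{ij}X_j\quad(i\neq j),\qquad
 \partial_jX_j=-\sum_l\beta_{lj}X_l-\lambda NA_j,\qquad
 \partial_jN=\lambda X_jA_j^T
\end{equation}
compatible for every $\lambda\in\R$. Here, $X_i\in\R^{2n}$ and $N$ is a $2n\times n$ matrix. Since the coefficients are skew-symmetric, we may and do assume that the \emph{frame} $\Phi=(X_1,\dots,X_n,N)$ takes its values in $O(2n)$.

We now fix a unit vector $\xi\in\R^n$ with positive entries and set
\[
 f=N\xi:\R^n\to S^{2n-1},\qquad a=A^T\xi.
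\]
It follows from \eqref{lax} that, for any $\eta\in\R^n$,
\begin{equation}\label{forms}
 \partial_jf=\lambda a_jX_j,\qquad\langle\partial_i\partial_jf,N\eta\rangle=-\lambda^2\delta_{ij}a_j\langle A_j,\eta\rangle.
\end{equation}
Hence, if $\lambda>0$ and all $a_j$ are positive then $f$ is an immersion with metric $\lambda^2\sum_ja_j^2dx_j^2$. Its Levi-Civita connection is the tangential part of \eqref{lax}, which is the system for $\lambda=0$. The latter being compatible, the metric is flat. The coordinate lines are lines of curvature and, since $\sum_ja_jA_j=\xi$, the diagonals $dx_1^2=\dots=dx_n^2$ are asymptotic lines in the sphere. This holds simultaneously for all admissible $\xi$ and $\lambda$. The solution $A=\Id$ produces the Clifford tori \eqref{clifford}.

\begin{definition}
A submanifold of $S^{2n-1}\subset\R^{2n}$ is \emph{irreducible} if no open piece of it is a product of two submanifolds of positive dimension lying in complementary orthogonal subspaces of $\R^{2n}$. The \emph{graph} of a solution $A$ has the indices as its vertices, with $i$ and $j$ being joined if $\beta_{ij}$ or $\beta_{ji}$ does not vanish identically.
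\end{definition}

\begin{theorem}\label{irreducible}
If the graph of $A$ is connected then the immersion $f$ is irreducible.
\end{theorem}

\begin{proof}
On a product, the tangent spaces of the factors form two parallel distributions which are invariant under all shape operators in $\R^{2n}$. By \eqref{forms}, the shape operator of the normal $NA_j$ is a non-zero multiple of the projection onto $X_j$. Accordingly, each distribution is spanned by some of the $X_j$. If $X_i$ and $X_j$ belong to different distributions then parallelism and $\partial_jX_i=\beta_{ij}X_j$ imply that $\beta_{ij}$ vanishes on an open set and, by analyticity, everywhere. The graph is therefore disconnected.
\end{proof}

\section{Mirrors and closing conditions}

\begin{definition}
A hyperplane $x_j=\mbox{const}$ is a \emph{mirror} of a solution $A$ if $A\circ\varrho=A$, where $\varrho$ is the reflection in that hyperplane.
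\end{definition}

In this situation, \eqref{codazzi} shows that the coefficients $\beta_{jl}$ are odd with respect to $\varrho$, while all other coefficients are even. In particular, $\partial_lX_j=\beta_{jl}X_l=0$ on the mirror for $l\neq j$, so that $X_j$ is a constant vector $\nu$ there. Let $S$ be the reflection of $\R^{2n}$ in $\nu^\perp$. The vectors $-SX_j\circ\varrho$ and $SX_l\circ\varrho$, $l\neq j$, together with $SN\circ\varrho$, form a solution of \eqref{lax} which coincides with $\Phi$ on the mirror and hence everywhere. We conclude that $f\circ\varrho=Sf$.

Suppose that $x_j=0$ and $x_j=L_j>0$ are mirrors for every $j$. We denote the values of $X_j$ on these mirrors by $\nu_j^-$ and $\nu_j^+$ respectively, and the angle between $\nu_j^-$ and $\nu_j^+$ by $\theta_j$. These \emph{mirror angles} depend on $\lambda$ and may be computed along any $x_j$-line.

\begin{theorem}\label{closing}
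There exist constants $\delta_0,C>0$, depending only on $\xi$, with the following property. Let $\lambda>0$ and suppose that $\theta_j=\pi/r_j$ with integers $r_j\geq2$. Assume that, for some $\delta\leq\delta_0$,
\begin{equation}\label{small}
 |A-\Id|\leq\delta,\quad|\Phi-\Phi(0)|\leq\delta\qquad\mbox{on}\quad\mathcal Q=\prod_j[-L_j,L_j].
\end{equation}
Then, in the coordinates $\psi_j=\theta_jx_j/L_j$, the map $f$ is an embedding of $\R^n/2\pi\Z^n$ with flat induced metric. After an isometry of $\R^{2n}$, its $C^1$-distance from the Clifford torus \eqref{clifford} is at most $C\delta$.
\end{theorem}

\begin{proof}
Mirrors belonging to different indices intersect, so that $\nu_j^\pm\perp\nu_l^\pm$ for $j\neq l$. Hence, $\R^{2n}$ is the orthogonal sum of the planes spanned by the pairs $\nu_j^\pm$. We identify the $j$th plane with $\C$ in such a way that $\nu_j^-=i$ and $\nu_j^+=ie^{i\theta_j}$. Let $\zeta_j$ and $\zeta_j^+$ be the vectors corresponding to $1$ and $e^{i\theta_j}$. Composition of the two reflections shows that the translation by $2L_j\e_j$ multiplies the $j$th component of $f$ by $e^{2i\theta_j}$ and preserves the others. Thus, $f$ is $2\pi$-periodic in each $\psi_j$. Moreover, $a=\xi+O(\delta)$ has positive entries, so that $f$ is a flat immersion.

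At the point $p=L_j\e_j$, we have $X_j=\nu_j^+$ and $X_l=\nu_l^-$ for $l\neq j$. Consequently, $\zeta_j^+$ lies in the range of $N(p)$ and $N(p)^T\zeta_j^+$ is a unit vector. Since $\nu_j^-=\cos\theta_j\,\nu_j^++\sin\theta_j\,\zeta_j^+$ and $N(0)^T\nu_j^-=0$, integration of \eqref{lax} from $0$ to $p$ yields
\[
 \sin\theta_j\,N(p)^T\zeta_j^+=N(p)^T\nu_j^-=\lambda\int_0^{L_j}\langle X_j,\nu_j^-\rangle A_j\,dx_j=\lambda L_j\big(\e_j+O(\delta)\big).
\]
By \eqref{small}, $\theta_j=O(\delta)$. It follows that $\theta_j=\lambda L_j(1+O(\delta))$ and $N(p)\e_j=\zeta_j+O(\delta)$. Hence, on $\mathcal Q$,
\[
 f=\sum_j\xi_j\zeta_j+O(\delta),\qquad
 \frac{\partial f}{\partial\psi_j}=\frac{\lambda L_j}{\theta_j}\,a_jX_j=\xi_j\nu_j^-+O(\delta).
\]
The Clifford torus obeys the same estimates on $\mathcal Q$, where $\psi=O(\delta)$, and transforms in the same way under the translations by $2L_j\e_j$. The two maps are therefore $O(\delta)$-close in $C^1$ everywhere. Finally, embeddings of a compact manifold form a $C^1$-open set.
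\end{proof}

\section{Flat tori of even dimension}

We now seek solutions in the form of Cayley transforms. The following lemma is used in both this section and the next.

\begin{lemma}\label{cayley}
Let $M$ be a real-analytic skew-symmetric matrix function on $\R^n$ and let $v_j$ be real-analytic vector functions such that
\begin{equation}\label{first}
 \partial_jM=\big((\Id-M)\e_j\big)\wedge v_j,\qquad\langle v_j,\e_j\rangle=0.
\end{equation}
Let $V$ and $\dot V$ be the matrices with columns $v_j$ and $\partial_jv_j$ respectively. If there exists a diagonal matrix function $D$ such that
\begin{equation}\label{second}
 2VV^T-\dot V(\Id+M)-(\Id-M)\dot V^T-(\Id-M)D(\Id+M)=0
\end{equation}
then $A=(\Id-M)(\Id+M)^{-1}$ solves the generalised wave equation with
\begin{equation}\label{beta}
 \beta_{jl}=-2\big\langle(\Id-M)^{-1}v_j,\e_l\big\rangle,\qquad l\neq j.
\end{equation}
\end{lemma}

\begin{proof}
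Put $R=(\Id+M)^{-1}$, so that $R^T=(\Id-M)^{-1}$, $A=2R-\Id$ and $A^TR=R^T$. Let $b_j=-2R^Tv_j$ and $B_{jl}=\langle b_j,\e_l\rangle$. By \eqref{first},
\[
 A^T\partial_jA=-2R^T(\partial_jM)R=\e_j\wedge b_j,
\]
which is \eqref{codazzi} with $\beta_{jl}=B_{jl}$ for $l\neq j$. Furthermore,
\[
 \partial_jR^T=R^T(\partial_jM)R^T=\e_jv_j^TR^T-R^Tv_j\e_j^TA^T,\qquad
 \e_j^TA^Tv_j=-\e_j^T(b_j+v_j)=-B_{jj}.
\]
For $l\neq j$, we thus obtain $\partial_j\beta_{jl}=B_{jj}B_{jl}-2\langle R^T\partial_jv_j,\e_l\rangle$. Accordingly, the left-hand sides of \eqref{gauss} are the off-diagonal entries of
\[
 B^TB-2R^T\dot V-2\dot V^TR=2R^T\big(2VV^T-\dot V(\Id+M)-(\Id-M)\dot V^T\big)R,
\]
and this matrix equals $2D$ by \eqref{second}.
\end{proof}

For $\omega>0$ and $0<k<1$, we introduce
\begin{equation}\label{G}
 G(x)=\frac{\cn(\omega x,k)}{\omega k'},\qquad c=\omega^2(2k^2-1),\qquad I=\omega^4k^2k'^2,\qquad L=\frac{2\mathsf K(k)}{\omega}.
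\end{equation}
Here and below, $\mathsf K$ and $\mathsf E$ are the complete elliptic integrals \cite{NIST}. The function $G$ is even about $0$ and about $L$, and satisfies
\begin{equation}\label{ode}
 G'^2=1+cG^2-IG^4,\qquad G''=\kappa G,\qquad\kappa=c-2IG^2.
\end{equation}
In particular, $G'=\pm1$ at the zeros of $G$.

Consider functions $G_j(x_j)$ of this type, a constant skew-symmetric matrix $M^0$ and
\[
 M=\G M^0\G,\qquad\G=\diag(G_j).
\]
The vector $\G M^0\e_j$ is independent of $x_j$, orthogonal to $\e_j$ and parallel to $M\e_j$. Hence, \eqref{first} holds with
\begin{equation}\label{vj}
 v_j=-G_j'\,\G M^0\e_j.
\end{equation}
If $\G'$, $\kappa$, $c$ and $I$ are regarded as diagonal matrices then $V=-\G M^0\G'$ and $\dot V=-M\kappa$. The left-hand side of \eqref{second} becomes $\G\mathcal E\G$, where
\begin{equation}\label{E}
 \mathcal E=M^0\Gamma M^0+[M^0,\kappa+D]-D\G^{-2},\qquad\Gamma=\G^2(2\kappa+D)-2\G'^2.
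\end{equation}
The choice $D_j=2I_jG_j^2$ makes all three diagonal matrices constant since, by \eqref{ode},
\begin{equation}\label{constants}
 \Gamma_j=-2,\qquad\kappa_j+D_j=c_j,\qquad D_jG_j^{-2}=2I_j.
\end{equation}
If all $G_j$ have the same parameters then $\mathcal E=-2(M^0)^2-2I\,\Id$, which vanishes for $M^0=\sqrt I\,J$. On setting $\omega=1$, we arrive at the following result.

\begin{theorem}\label{solution}
For any $0<k<1$ and any skew-symmetric orthogonal matrix $J$, formula \eqref{explicit} defines a solution of the generalised wave equation. The hyperplanes $x_j=0$ and $x_j=2\mathsf K(k)$ are mirrors.
\end{theorem}

The mirror angles are determined by a system of only three linear equations. For given $(\omega,k)$, let
\begin{equation}\label{three}
 y'=-2\sqrt I\,Gz-\lambda s,\quad z'=2\sqrt I\,Gy,\quad s'=\lambda y,\qquad(y,z,s)(0)=(1,0,0),
\end{equation}
and define
\begin{equation}\label{length}
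 \Theta(\lambda;\omega,k)=\arccos y(L),\qquad
 E(\omega,k)=\frac{4\mathsf E(k)-2\mathsf K(k)}{\omega}=\frac\pi\omega\Big(1-\frac34k^2+O(k^4)\Big).
\end{equation}

\begin{lemma}\label{angle}
Let $x_j=0$ and $x_j=L$ be mirrors of a solution. Suppose that, along some $x_j$-line, $A=\Id$ and $\beta_{lj}=2w_lG(x_j)$ for a constant vector $w$ with $|w|^2=I$. Then $\theta_j=\Theta(\lambda;\omega,k)$. Moreover, locally uniformly in the region $E>0$,
\begin{equation}\label{theta}
 \Theta(\lambda;\omega,k)=\lambda E(\omega,k)+O(\lambda^3),\qquad\lambda\searrow0.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{lax}, the scalar products $y,z,s$ of $\nu_j^-$ with $X_j$, $I^{-1/2}\sum_lw_lX_l$ and $N\e_j$ satisfy \eqref{three}. This proves the first assertion. For $\lambda=0$, the solution of \eqref{three} is
\begin{equation}\label{zero}
 y=-\kappa/\omega^2=2\dn^2(\omega x,k)-1,\qquad z=-2\sqrt I\,G'/\omega^2,\qquad s=0,
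\end{equation}
so that $y(L)=1$, $z(L)=0$ and $\int_0^Ly\,dx=E$. In general, $y$ and $z$ are even functions of $\lambda$ and $s$ is odd. Hence, $z(L)=O(\lambda^2)$ and $s(L)=\lambda E+O(\lambda^3)$. Since $\sin^2\Theta=z(L)^2+s(L)^2$, we obtain \eqref{theta}.
\end{proof}

We denote by $\mathcal J$ a connected component of the compact manifold of skew-symmetric orthogonal $n\times n$ matrices.

\begin{theorem}\label{even}
Let $n\geq4$ be even. For all sufficiently small $k>0$ and all sufficiently large integers $r$, the solutions \eqref{explicit} generate a continuous family $f_J$, $J\in\mathcal J$, of real-analytic isometric embeddings of one and the same flat torus into $S^{2n-1}$. This family has the following properties.
\begin{itemize}
\item If $J$ consists of $2\times2$ diagonal blocks then $f_J$ is a product of $n/2$ flat tori lying in three-spheres.
\item For all $J$ in a dense open subset of $\mathcal J$, the torus $f_J$ is irreducible.
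\item Up to reparametrisation and congruence, the $C^1$-distance of $f_J$ from the Clifford torus \eqref{clifford} is $O(k+1/r)$.
\end{itemize}
\end{theorem}

\begin{proof}
Consider an $x_j$-line on which $G(x_l)=0$ for all $l\neq j$. There, $M=0$ and, by \eqref{beta} and \eqref{vj},
\begin{equation}\label{line}
 \beta_{lj}=2G_l'M^0_{jl}\,G_j,\qquad G_l'=\pm1.
\end{equation}
Since $\sum_l(M^0_{jl})^2=I$, Lemma \ref{angle} applies. Thus, all mirror angles equal $\Theta(\lambda;1,k)$, independently of $j$ and $J$. By \eqref{theta}, there exists a value $\lambda=O(1/r)$ for which $\Theta=\pi/r$. We have $M=O(k)$, and the coefficients of \eqref{lax} are $O(k+\lambda)$ on a cube $\mathcal Q$ of bounded size. Hence, Theorem \ref{closing} applies with $\delta=O(k+1/r)$, uniformly in $J$.

In order to determine the metric, let $X_j^0$ be the solution of \eqref{lax} for the value $0$ of the spectral parameter. These vectors span a fixed $\R^n$, and the compatible system $\partial_ju=\lambda a_jX_j^0$ defines a local isometry $u$ into this space. The metric is periodic and hence complete, so that $u$ is an isometry onto $\R^n$. By \eqref{zero}, it maps the mirrors $x_j=0$ and $x_j=L$ to parallel hyperplanes, and hyperplanes belonging to different indices are orthogonal. Along the above line, $a=\xi$, so that the distance between the two hyperplanes is $\lambda\xi_j\int_0^Ly\,dx=\lambda\xi_jE$. The torus is therefore rectangular with side lengths $2r\lambda E\xi_j$, which do not depend on $J$. We set $f_J=f\circ u^{-1}$, using the same initial values for all $J$.

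If $J$ is block diagonal then so are $A$ and $\beta$, and \eqref{lax} decouples into $n/2$ systems for surfaces. On the other hand, for any $j\neq l$, the component $\mathcal J$ contains a signed permutation matrix with $J_{jl}\neq0$. By analyticity, all off-diagonal entries of $J$ are non-zero on a dense open subset of $\mathcal J$. On this subset, \eqref{line} shows that the graph of $A$ is complete, and Theorem \ref{irreducible} applies.
\end{proof}

\section{Flat tori of odd dimension}

In this section, we write $n=d+1$, label the coordinates by $0,1,\dots,d$ and put $t=x_0$. The indices $j$ and $l$ range from $1$ to $d$.

\subsection{A system of coupled oscillators}

We retain the ansatz $M=\G M^0\G$ with functions $G_j$ of the form \eqref{G}, which now have individual parameters $(\omega_j,k_j)$. However, we set $G_0=1$ and
\begin{equation}\label{star}
 M^0(t)=\begin{pmatrix}0&F^T\\-F&\Omega\end{pmatrix},\qquad\Omega'=F\wedge F',
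\end{equation}
where $F(t)\in\R^d$ is also regarded as a vector in $\R^{d+1}$ orthogonal to $\e_0$. Then, $(M^0)'=(\e_0+F)\wedge F'$ and $(\Id-M)\e_0=\G(\e_0+F)$. Hence, \eqref{first} holds with \eqref{vj} and $v_0=\G F'$.

The matrices $V$ and $\dot V$ acquire the additional terms $\G F'\e_0^T$ and $\G F''\e_0^T$. Consequently, the left-hand side of \eqref{second} is
\[
 \G\Big(\mathcal E+2F'F'^T-F''(\e_0+F)^T-(\e_0+F)F''^T\Big)\G,
\]
where $\mathcal E$ is given by \eqref{E} with $\kappa_0=0$. We keep $D_j=2I_jG_j^2$, so that \eqref{constants} remains valid, and choose $D_0=2|F|^2$. Then $\Gamma_0=D_0$. With the abbreviation
\[
 W=c+2\Omega-2FF^T,\qquad c=\diag(c_1,\dots,c_d),
\]
the symmetric matrix in brackets has the following blocks. Its $(0,0)$-entry is $2|F|^2-D_0=0$, the remainder of its first column is $WF-F''$ and, if $F''=WF$, its $d\times d$ block is
\[
 -2|F|^2FF^T-2\Omega^2+[\Omega,c]-2I+2F'F'^T-WFF^T-FF^TW^T
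 =\tfrac12\big(WW^T+4F'F'^T-c^2-4I\big).
\]
Since $c_j^2+4I_j=\omega_j^4$, Lemma \ref{cayley} leads to the following conclusion.

\begin{theorem}\label{oscillators}
Suppose that $F$ and the skew-symmetric matrix $\Omega$ satisfy
\begin{gather}
 F''=WF,\qquad\Omega'=F\wedge F',\label{system}\\
 WW^T+4F'F'^T=\diag(\omega_j^4)\label{integral}
\end{gather}
on $\R$. Then the Cayley transform of $M=\G M^0\G$ solves the generalised wave equation.
\end{theorem}

The system \eqref{system} implies that $W'=-4F'F^T$, so that the left-hand side of \eqref{integral} is a first integral. Thus, \eqref{integral} only constrains the initial data. Its diagonal entries read
\begin{equation}\label{energy}
 F_j'^2-c_jF_j^2+F_j^4+\frac14\sum_{l\neq j}W_{jl}^2=I_j.
\end{equation}
If all $c_j$ are negative then the solutions are bounded and exist for all $t$. In this case, we may use \eqref{energy} to define $I_j$ and, provided that $I_j>0$, recover the parameters of $G_j$ from
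\begin{equation}\label{recover}
 \omega_j^4=c_j^2+4I_j,\qquad 2k_j^2-1=c_j/\omega_j^2.
\end{equation}
Moreover, $F$ and $\Omega$ are even about any zero of the vector $F'$. Each such zero therefore defines a mirror.

The hyperplanes $x_j=0$ and $x_j=L_j=2\mathsf K(k_j)/\omega_j$ are likewise mirrors. Assume that $F_j$ has a zero and consider an $x_j$-line on which $F_j=0$ and $G_l=0$ for $l\neq j$. There, $M=0$, the relation \eqref{line} holds and $\beta_{0j}=-2F_j'G_j$. By \eqref{energy}, $F_j'^2+\sum_l\Omega_{jl}^2=I_j$ on this line. Lemma \ref{angle} now shows that
\begin{equation}\label{thetaj}
 \theta_j=\Theta(\lambda;\omega_j,k_j)=\lambda E_j+O(\lambda^3),\qquad E_j=E(\omega_j,k_j).
\end{equation}

In order to treat the remaining direction, we assume that $F'(0)=0$ and use the $t$-line $x_j=L_j/2$, on which $G_j=0$, $G_j'=-1$ and $M=0$. Along this line,
\begin{equation}\label{edges}
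 \beta_{j0}=-2F_j.
\end{equation}
The scalar products $p_0$, $p=(p_1,\dots,p_d)$ and $s$ of any constant vector with $X_0$, $X_j$ and $N\e_0$ therefore obey
\begin{equation}\label{axis}
 p_0'=2\langle F,p\rangle-\lambda s,\qquad p'=-2p_0F,\qquad s'=\lambda p_0.
\end{equation}
For $\lambda=0$, this system may be solved algebraically. Indeed, by \eqref{system} and \eqref{integral}, the rows of the $d\times(d+1)$ matrix
\begin{equation}\label{rows}
 \diag(\omega_j^{-2})\,\big(2F'\;\;W\big)
\end{equation}
are orthonormal solutions $(p_0,p)$. The solution belonging to $\nu_0^-$ has the initial value $(1,0)$ and completes them to an orthogonal matrix. Hence, for small $F'$, its first component is
\begin{equation}\label{p0}
 p_0=\Big(1-4\sum_jF_j'^2/\omega_j^4\Big)^{1/2}.
\end{equation}

Given $L_0>0$, let $E_0$ be the integral of \eqref{p0} over $[0,L_0]$. In terms of the solution of \eqref{axis} with $(p_0,p,s)(0)=(1,0,0)$, we define
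\[
 \sigma(\lambda)=\big(|p(L_0;\lambda)-p(L_0;0)|^2+s(L_0;\lambda)^2\big)^{1/2}.
\]
As $p$ is even and $s$ is odd in $\lambda$, the quotient $\sigma/\lambda$ extends analytically to $\lambda=0$ and
\begin{equation}\label{sigma}
 \sigma(\lambda)=\lambda E_0+O(\lambda^3).
\end{equation}
This quantity is defined whether or not $t=L_0$ is a mirror. If $F'(L_0)=0$ then $p_0(L_0;0)=1$ and $p(L_0;0)=0$. In that case, for small $\lambda$, the mirror angle $\theta_0$ is acute and $\sigma=\sin\theta_0$.

\subsection{Small oscillations}

From now on, $d$ is even. We fix distinct positive integers $q_1,\dots,q_d$ such that the skew-symmetric matrix
\begin{equation}\label{cauchy}
 \mathcal S_{jl}=\frac{1}{q_j^2-q_l^2}\quad(j\neq l),\qquad\mathcal S_{jj}=0
\end{equation}
is invertible. Such integers exist because $\det\mathcal S$ is a rational function of $q$ which does not vanish identically. Indeed, if $q_2\to q_1$, $q_4\to q_3,\dots$ and the pairs stay apart then $\mathcal S$ is dominated by its $2\times2$ diagonal blocks. For $n=3$, one may take $q=(1,2)$.

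Let $\ell$ be a large integer and put $\eps=\ell^{-1/2}$ and $L_0=\pi\ell$. For parameters $\tau\in\R^d$ and $\mu\in(0,\infty)^d$, we set
\begin{equation}\label{data}
 c_j=-\alpha_j^2,\quad\alpha_j=q_j+\eps^2\tau_j,\qquad F_j(0)=\eps q_j\sqrt{\mu_j},\quad F'(0)=0.
\end{equation}
All error terms in this subsection are uniform in $t$ and for $(\tau,\mu)$ in compact sets.

Since the $c_j$ are distinct, the implicit function theorem applies to the off-diagonal part of \eqref{integral}. Near the origin, this part is equivalent to analytic relations
\begin{equation}\label{omega}
 \Omega_{jl}=\frac{(c_j+c_l)F_jF_l-2F_j'F_l'}{c_l-c_j}+O\big(|F|^4+|F'|^4\big).
\end{equation}
We use them to define $\Omega(0)$, and then define $I_j$, $\omega_j$ and $k_j$ by \eqref{energy} and \eqref{recover}. This yields
\begin{equation}\label{parameters}
 I_j=\eps^2q_j^4\mu_j+O(\eps^4),\quad k_j^2=\eps^2\mu_j+O(\eps^4),\quad\omega_j=q_j+\eps^2(\tau_j+q_j\mu_j)+O(\eps^4).
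\end{equation}
By \eqref{energy}, $F$, $F'$ and $\Omega$ are $O(\eps)$ for all $t$. Hence, \eqref{omega} holds for all $t$, so that $\Omega=O(\eps^2)$ and $F_j'^2+\alpha_j^2F_j^2=I_j+O(\eps^4)$. We may therefore introduce phases $\vartheta_j$ by
\[
 \alpha_jF_j-iF_j'=\rho_je^{i\vartheta_j},\qquad\vartheta_j(0)=0,\qquad\rho_j=\eps q_j^2\sqrt{\mu_j}+O(\eps^3).
\]

\begin{lemma}\label{averaging}
As $\ell\to\infty$,
\[
 \vartheta_j(L_0)/\pi=\ell q_j+P_j+O(\eps^2),\qquad E_0/E_j=\ell q_j+Q_j+O(\eps^2),
\]
where
\[
 P_j=\tau_j+q_j\Big(\frac34\mu_j+\sum_{l\neq j}\frac{q_l^2\mu_l}{q_j^2-q_l^2}\Big),\qquad
 Q_j=\tau_j+q_j\Big(\frac34\mu_j-\sum_{l\neq j}\mu_l\Big).
\]
The linear map $(\tau,\mu)\mapsto(P,Q)$ is invertible.
\end{lemma}

\begin{proof}
Insertion of \eqref{omega} into \eqref{system} gives $F_j''=-\alpha_j^2F_j+H_j$ with
\[
 H_j=-2F_j^3+4\sum_{l\neq j}\frac{c_jF_jF_l^2-F_j'F_lF_l'}{c_l-c_j}+O(\eps^5).
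\]
Since $\vartheta_j'=\alpha_j-H_j\cos\vartheta_j/\rho_j$, we obtain
\[
 \vartheta_j'=\alpha_j+\eps^2\Big(2q_j\mu_j\cos^4\vartheta_j
 +\sum_{l\neq j}\frac{q_l^2\mu_l\big(4q_j\cos^2\vartheta_j\cos^2\vartheta_l+q_l\sin2\vartheta_j\sin2\vartheta_l\big)}{q_j^2-q_l^2}\Big)+O(\eps^4).
\]
The bracket is a trigonometric polynomial with constant term $P_j-\tau_j$. Its other harmonics $e^{\pm i\chi}$ have $\chi\in\{2\vartheta_j,4\vartheta_j,2\vartheta_l,2\vartheta_j\pm2\vartheta_l\}$. In each case, $\chi'=m+O(\eps^2)$ with an integer $m\neq0$, so that $e^{i\chi}=(e^{i\chi})'/(im)+O(\eps^2)$. The integral of $e^{i\chi}$ over $[0,L_0]$ is therefore $O(1)$, and the first formula follows.

By \eqref{p0}, $p_0=1-2\eps^2\sum_l\mu_l\sin^2\vartheta_l+O(\eps^4)$. The same argument, together with \eqref{length} and \eqref{parameters}, shows that
\[
 E_0=\pi\ell\Big(1-\eps^2\sum_l\mu_l+O(\eps^4)\Big),\qquad
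 E_j=\frac{\pi}{q_j}\Big(1-\eps^2\Big(\frac{\tau_j}{q_j}+\frac74\mu_j\Big)+O(\eps^4)\Big).
\]
Division gives the second formula. Finally, $P_j-Q_j=q_j^3(\mathcal S\mu)_j$. Hence, $(P,Q)$ determines $\mu$ and then $\tau$.
\end{proof}

\subsection{The period problem}

It remains to make $t=L_0$ a mirror and, at the same time, to make all $n$ mirror angles integer fractions of $\pi$.

\begin{theorem}\label{odd}
Let $n\geq3$ be odd. For every sufficiently large $\ell$, there exist parameters $(\tau,\mu)$ and $\lambda>0$ for which the solution defined by \eqref{data} generates an irreducible real-analytic flat torus embedded in $S^{2n-1}$. Its $C^1$-distance from the Clifford torus \eqref{clifford} is $O(\ell^{-1/2})$.
\end{theorem}

\begin{proof}
We write $z=(\tau,\mu)$ and $\Psi_0(z)=(P,Q)$. Let $z^0$ be the point with $\mu=(1,\dots,1)$ and $P=0$, and let $\mathcal B$ be a closed ball centred at $z^0$ on which all $\mu_j$ are positive. There exists a number $h>0$ with the following property. If $\Psi:\mathcal B\to\R^{2d}$ is continuous and
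\begin{equation}\label{brouwer}
 |\Psi-\Psi_0|\leq h\quad\mbox{on }\mathcal B,\qquad|Y-\Psi_0(z^0)|\leq h
\end{equation}
then $\Psi(z)=Y$ has a solution. Indeed, for small $h$, the map $z\mapsto\Psi_0^{-1}(Y+\Psi_0(z)-\Psi(z))$ takes $\mathcal B$ into itself and has a fixed point by Brouwer's theorem.

We fix $\ell$ so large that the vector of error terms in Lemma \ref{averaging} has norm at most $h/2$ on $\mathcal B$. By \eqref{sigma} and the implicit function theorem, for every large integer $r_0$, the equation $\sigma(\lambda)=\sin(\pi/r_0)$ has a solution
\[
 \lambda(z)=\frac{\pi}{r_0E_0}+O(r_0^{-3})
\]
which is continuous on $\mathcal B$. Now, define
\[
 \Psi(z)=\Big(\frac{\vartheta_j(L_0)}{\pi}-\ell q_j,\;\;\frac{\pi}{r_0\,\Theta(\lambda(z);\omega_j,k_j)}-\ell q_j\Big)_{j=1,\dots,d}.
\]
As $r_0\to\infty$, the quotient $\pi/(r_0\Theta)$ tends to $E_0/E_j$ uniformly on $\mathcal B$ by \eqref{theta}. We choose integers $r_j$ such that $|r_j/r_0-\ell q_j-Q_j(z^0)|\leq1/r_0$ and put $Y=(0,\,r_j/r_0-\ell q_j)_j$. For large $r_0$, the conditions \eqref{brouwer} are satisfied and $r_j\geq2$. Thus, there exists a point $z\in\mathcal B$ at which
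\[
 \vartheta_j(L_0)=\pi\ell q_j,\qquad\Theta(\lambda;\omega_j,k_j)=\pi/r_j,\qquad\sigma(\lambda)=\sin(\pi/r_0).
\]
The first equations imply that every $F_j$ has a zero and that $F'(L_0)=0$. Accordingly, $t=L_0$ is a mirror with $\theta_0=\pi/r_0$, and \eqref{thetaj} gives $\theta_j=\pi/r_j$.

We next verify \eqref{small}. The functions $G_j$ and $G_j'$ are bounded independently of $\ell$, so that $M$, $A-\Id$ and all coefficients $\beta$ are $O(\eps)$. Consider first the frame for $\lambda=0$. Along the $t$-line $x_j=L_j/2$, the matrix $N$ is constant and the components of $X_0,\dots,X_d$ in a fixed orthonormal basis form the orthogonal completion of \eqref{rows}. This matrix is $\diag(1,-1,\dots,-1)+O(\eps)$ for all $t$. Since every point of $\mathcal Q$ lies within a bounded distance of that line, the frame varies by $O(\eps)$ on $\mathcal Q$. For fixed $\ell$, the frame belonging to $\lambda(z)$ converges uniformly on $\mathcal Q$ to the frame belonging to $0$ as $r_0\to\infty$, uniformly in $z\in\mathcal B$. Hence, for large $r_0$, Theorem \ref{closing} applies with $\delta=O(\eps)$.

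Finally, by \eqref{edges}, the vertex $0$ of the graph of $A$ is joined to all other vertices. The torus is therefore irreducible by Theorem \ref{irreducible}.
\end{proof}

Theorems \ref{even} and \ref{odd} together give the result announced in the introduction.

\begin{corollary}\label{main}
For every $n\geq3$, every Clifford torus in $S^{2n-1}$ is the $C^1$-limit of a sequence of embedded real-analytic flat $n$-tori in $S^{2n-1}$ which are irreducible. In particular, flat $n$-tori in $S^{2n-1}$ need not be products of circles and flat tori in three-spheres, not even locally.
\end{corollary}

\begin{remark}
The corollary is an existence statement. We do not obtain an analogue of the classification of Kitagawa and Weiner, and our method only produces tori with $n$ families of mirrors. We have also not examined whether the solutions used here belong to the finite type classes of \cite{FP,Brander}.
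\end{remark}

\end{document}
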